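\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\scrX}{\mathscr{X}}
\newcommand{\scrY}{\mathscr{Y}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\title{Strong property (T) for lattices on affine buildings}
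\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Lafforgue's strong property (T), with respect to every superreflexive Banach space, for all cocompact (more generally, undistorted) lattices on irreducible affine buildings of dimension at least two. We also show that no lattice on such a building has the approximation property of Haagerup and Kraus. No ambient algebraic group is needed, so exotic buildings are covered; in types $\widetilde{\rm C}_2$ and $\widetilde{\rm G}_2$ even the case of Hilbert spaces was open. The proof rests on an exact factorization, along core sequences, of conditional expectations attached to harmonic measures. It survives the removal of a small proportion of the chambers. As a result, a Banach space has non-trivial type if and only if some infinite hyperbolic group has the fixed point property on all spaces finitely representable in it.
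\end{abstract}

\maketitle

\section*{Introduction}
The subject of this paper is the rigidity of groups acting on affine buildings, as seen through their actions on Banach spaces. Two theories meet here: the combinatorial geometry of buildings, and the functional analysis that grew out of Kazhdan's property (T). We say a few words about each before stating the results.

By Tits' classification, a thick locally finite irreducible affine building of dimension at least three comes from an algebraic group over a local field. In dimension two, that is in types $\widetilde{\rm A}_2$, $\widetilde{\rm C}_2$ and $\widetilde{\rm G}_2$, there are also exotic buildings. Their lattices can be very far from linear groups: by the work of Titz Mite--Witzel \cite{TW} and L\'ecureux--Witzel \cite{LW}, some simple groups act properly and cocompactly on buildings of type $\widetilde{\rm C}_2$. One wants to know which rigidity properties of arithmetic groups such lattices retain. In the cocompact case, property (T) \cite{OppAff} and the normal subgroup theorem \cite{BFL, LW} are now known in all three types.

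Strong property (T) was introduced by V.~Lafforgue \cite{Laf08}, and we use it in the form given in \cite{LSW}. A finitely generated group has \emph{strong property (T)} with respect to a Banach space $E$ if there are $s>0$ and finitely supported probability measures $\nu_n$ on the group with the following property: for every representation $\pi$ on $E$ with $\|\pi(g)\| = O(e^{s\,\mathrm{length}(g)})$, the operators $\pi(\nu_n)$ converge in norm to a projection onto the invariant vectors. A closely related notion is \emph{property} $({\rm F}_E)$ of \cite{BFGM}, which asks that every affine isometric action on $E$ have a fixed point.

Lattices in simple algebraic groups of higher rank over non-Archimedean local fields have strong property (T) with respect to all spaces of non-trivial Rademacher type \cite{Laf09, Liao, dlS}. For exotic buildings, the best result so far is due to L\'ecureux, de la Salle and Witzel \cite{LSW}. It treats type $\widetilde{\rm A}_2$, for a class of so-called admissible spaces which contains the subquotients of non-commutative $L^p$-spaces, $1<p<\infty$. These authors conjecture that every space of non-trivial type is admissible. In the other two types the analogous rigidity was expected, see the introduction of \cite{LW}, but to our knowledge it was not known for Hilbert spaces.

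Let $\scrX$ be a thick locally finite irreducible affine building of dimension at least two, with gallery distance $d$ and a base chamber $o$. A \emph{lattice} on $\scrX$ is a group $\Gamma$ acting by automorphisms, with finite chamber stabilizers $\Gamma_y$, such that the sum of $|\Gamma_y|^{-1}$ over the orbits of chambers is finite. We put $|g| = d(o, go)$. The lattice is \emph{undistorted} if it is finitely generated and its word length is $O(1+|g|)$. Cocompact lattices are undistorted.

\begin{maintheorem}
\label{thm:A}
Let $\Gamma$ be a lattice on $\scrX$. There are finitely supported probability measures $\nu_n$ on $\Gamma$ with the following property. For every superreflexive Banach space $E$ there are $s, \varepsilon, K > 0$ such that each representation $\pi$ of $\Gamma$ on $E$ satisfying $\|\pi(g)\| \leqslant L e^{s|g|}$ admits a projection $P$ onto its invariant vectors, with $\pi(g)P = P\pi(g) = P$ and
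\[
\|\pi(\nu_n) - P\| \leqslant K L^2 e^{-\varepsilon n}.
\]
In particular, if $\Gamma$ is undistorted, then it has strong property {\rm (T)} with respect to $E$, and property $({\rm F}_E)$.
\end{maintheorem}

For uniformly convex $E$, the constants depend on $E$ only through its modulus of convexity. The theorem settles the Hilbert space problem in all types. In type $\widetilde{\rm A}_2$ it gives, for all superreflexive spaces, the conclusion predicted by the conjecture of \cite{LSW}. For exotic buildings we do not reach the remaining spaces of non-trivial type. The same estimates give the next theorem, which extends results of \cite{LdlS} for $\SL_3$ and of \cite{LSW} for type $\widetilde{\rm A}_2$.

\begin{maintheorem}
\label{thm:B}
No lattice $\Gamma$ on $\scrX$ has the approximation property of Haagerup and Kraus. Hence $\Gamma$ is not weakly amenable, and $C^*_r(\Gamma)$ fails the operator space approximation property.
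\end{maintheorem}

Both theorems apply to the groups of \cite{TW, LW}. There are therefore infinite, finitely presented, simple groups which have strong property (T), fix a point on every superreflexive space, and lack the approximation property.

Our last theorem leaves the class of lattices. Every hyperbolic group acts properly by isometries on some $\ell^p$-space with $1<p<\infty$ \cite{Yu}, and one may ask whether a single uniformly convex space could serve for all of them. Random groups show that an $L^p$-space cannot \cite{DM}, nor can a uniformly curved space \cite{dLdlS1, OppZuk}; see also \cite{OppRan} for recent work on random groups. Uniformly curved spaces form a class of superreflexive spaces to which spectral estimates can be transferred from Hilbert space. We know of no earlier result covering all uniformly convex spaces. The following statement covers them, and it identifies the exact range of the phenomenon.

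\begin{maintheorem}
\label{thm:C}
A Banach space $E$ has non-trivial type if and only if there is an infinite hyperbolic group having property $({\rm F}_{E'})$ for every Banach space $E'$ finitely representable in $E$. The group can be chosen to act freely and cocompactly on a two-dimensional ${\rm CAT}(0)$ simplicial complex.
\end{maintheorem}

The method shares its group-free viewpoint with the study of compactifications by R\'emy and Trojan \cite{RT}. There, harmonic measures and their disintegrations replace the missing group action. They are followed along \emph{core sequences}, which keep a constant distance to some walls and leave the others, and they degenerate to harmonic measures of a smaller building at infinity, called a fa\c cade. Our main estimate can be read in terms of such a degeneration. In dimension two, a core sequence running along a wall tends to a vertex of a fa\c cade which is a tree. We place one martingale difference for the harmonic measure of this tree between two conditional expectations based at distant terms of the sequence. Two facts then hold:
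\begin{itemize}
\item the resulting operator is exactly a product, with one factor for each term of the sequence;
\item each factor lives on a finite generalized polygon, and is a strict contraction when $E$ is uniformly convex.
\end{itemize}
This gives exponential decay without any computation in the large spheres of the building. The rest of the proof is convex geometry in one apartment.

We owe several other ideas to earlier work. Splitting an operator into many scales, with a fixed gain at each, is the principle of Lafforgue's fast Fourier transform argument \cite{Laf09}. Its combination with uniform convexity, and the use of products of averages ordered by a root system, are due to Oppenheim \cite{OppSL} and de Laat--de la Salle \cite{dLdlS2}, who work with root groups. The measure on marked apartments appears in \cite{BCL, BFL, LW}. Our treatment of non-cocompact lattices follows ideas of \cite{dlS, LSW}. Groups obtained by removing chambers from quotients of buildings, at random or not, were introduced by Barr\'e and Pichot \cite{BP1, BP2}.

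\subsection*{Choices and conventions}
Banach spaces are complex; the statements for real spaces follow by complexification. A space is superreflexive if and only if it has an equivalent uniformly convex norm \cite{Enflo}. Buildings carry their complete apartment system. We say \emph{alcove} for a chamber of the model apartment, and keep the word \emph{chamber} for the building. The letter $K$ without an index denotes a constant which may change from line to line.

\subsection*{Structure of the paper}
Section \ref{sec:1} constructs the measure and proves the independence rule on which all our identities rest. Section \ref{sec:2} contains the factorization along core sequences and the resulting decay. Section \ref{sec:3} converts this decay into an estimate for pairs of half-apartments. No lattice appears until Section \ref{sec:4}, where Theorems \ref{thm:A} and \ref{thm:B} are proved. Section \ref{sec:5} proves Theorem \ref{thm:C}. Appendix \ref{ap:1} establishes a connectedness property of finite generalized polygons.

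\section{Affine buildings and harmonic measures}
\label{sec:1}
In this section we attach a conditional expectation to each convex part of the model apartment, and we explain how to multiply these operators.

\subsection{Regions}
Let $\Phi$ be a reduced irreducible root system of rank at least two, viewed as a set of linear forms on a Euclidean space $\mathfrak{a}$, which we identify with its dual. The \emph{walls} $\{\alpha = k\}$, where $\alpha \in \Phi$ and $k \in \ZZ$, cut $\mathfrak{a}$ into alcoves. Let $\Sigma$ be the set of alcoves, and let $[\alpha \geqslant k] \subset \Sigma$ denote the \emph{half-apartment} on which $\alpha \geqslant k$. The affine Weyl group $W^a$ is generated by the reflections $r_i$, $i \in I$, in the walls of the fundamental alcove $c$. We write $\ell$ for its length function.

The building $\scrX$ has type $W^a$, and $C(\scrX)$ is its set of chambers. The Weyl distance on $C(\scrX)$ is denoted by $\delta$, and so is the one on $\Sigma$, given by $\delta(wc, w'c) = w^{-1}w'$. Since $\scrX$ is thick and its residues of rank two are spherical, it is regular: each panel of type $i$ lies in $q_i+1$ chambers, and $q_i = q_j$ when $r_i$ and $r_j$ are conjugate \cite[Section 2]{Park}. For a wall $M$ we may therefore set $q_M = q_i$, where $i$ is the type of any panel in $M$.

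A \emph{region} is a non-empty subset of $\Sigma$ which is convex for minimal galleries, or equivalently a non-empty intersection of half-apartments. A wall \emph{crosses} a set $Y \subset \Sigma$ if it separates two of its alcoves. Let $\calM(Y)$ be the set of such walls. Then
\begin{equation}
\label{eq:walls}
\calM\big(\conv(Y \cup Y')\big) = \calM(Y) \cup \calM(Y') \qquad \text{if } Y \cap Y' \neq \varnothing,
\end{equation}
and the convex hull of a finite set is finite. An \emph{isometry} from $Y$ to $C(\scrX)$ is a map preserving $\delta$. Every isometry extends to $\Sigma$ \cite[Theorem 5.73]{AB}. Its extension to $\conv(Y)$ is unique, because a minimal gallery is determined by its ends and its type.

\begin{lemma}
\label{lem:count}
Let $C \subset D$ be regions such that $\calM(D) \setminus \calM(C)$ is finite. Every isometry on $C$ has exactly $\prod_{M \in \calM(D) \setminus \calM(C)} q_M$ isometric extensions to $D$.
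\end{lemma}
\begin{proof}
If $C \neq D$, choose adjacent alcoves $a \in C$ and $a' \in D \setminus C$, say $\delta(a,a') = r_i$. Some half-apartment contains $C$ but not $a'$, so the wall $M$ between $a$ and $a'$ does not cross $C$. Thus $\ell(\delta(b,a) r_i) > \ell(\delta(b,a))$ for all $b \in C$. It follows that an isometry $\iota$ on $C$ extends to $a'$ by any of the $q_M$ chambers which are $i$-adjacent to $\iota(a)$ and distinct from it. Each choice extends uniquely to $C' = \conv(C \cup \{a'\})$. By \eqref{eq:walls} we have $\calM(C') = \calM(C) \cup \{M\}$, and we conclude by induction.
\end{proof}

\subsection{The measure on marked apartments}
Let $\calF$ be the set of isometries $\varphi : \Sigma \to C(\scrX)$, with the topology of pointwise convergence. By Lemma \ref{lem:count}, there is a unique Borel measure $\mu$ on $\calF$ such that
\[
\mu\big\{\varphi : \varphi|_C = \iota\big\} = \prod_{M \in \calM(C)} q_M^{-1}
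\]
for every finite region $C$ and every isometry $\iota$ on $C$. It is invariant under type-preserving automorphisms of $\scrX$. For $z \in \Sigma$ and $x \in C(\scrX)$, the compact open set $\calF(z,x) = \{\varphi : \varphi(z) = x\}$ has measure one. If the image of the tip of a sector is prescribed, then the chamber at infinity of the image of that sector is distributed according to the harmonic measure used in \cite{RT}.

For a region $C$, a function on $\calF$ is called \emph{$C$-measurable} if it is measurable with respect to the variables $\varphi(z)$, $z \in C$. Let $\EE_C$ be the corresponding conditional expectation, and write $\EE_z$ for $\EE_{\{z\}}$. For any Banach space $E$ it is a contractive projection on $L^2(\calF; E)$. \emph{All operator norms in Sections \ref{sec:1}--\ref{sec:3} are taken on this space}, unless stated otherwise. If $C \subset D$, then $\EE_C\EE_D = \EE_D\EE_C = \EE_C$. If $C_n$ increases to $C$, then $\EE_{C_n} \to \EE_C$ strongly, by martingale convergence. Finally $\EE_\Sigma = 1$.

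When $z \in C$, the operator $\EE_C$ acts separately on each summand of
\begin{equation}
\label{eq:blocks}
L^2(\calF;E) = \bigoplus_{x \in C(\scrX)} L^2\big(\calF(z,x);E\big).
\end{equation}
Hence it is also defined on locally square integrable functions. For the same reason, a polynomial $T$ in operators $\EE_C$, with all the regions $C$ containing $z$, acts on each summand with norm at most $\|T\|$.

\begin{lemma}
\label{lem:indep}
Let $C' \subset C$ and $D$ be regions such that $C' \cap D \neq \varnothing$ and $\calM(C) \cap \calM(D) \subset \calM(C')$. Then
\[
\EE_C \EE_D = \EE_{C'} \EE_D \qquad\text{and}\qquad \EE_D \EE_C = \EE_D \EE_{C'}.
\]
If moreover $C' \subset D$, then $\EE_C\EE_D = \EE_D\EE_C = \EE_{C'}$.
\end{lemma}
\begin{proof}
It suffices to treat scalar functions, and then the second identity is the adjoint of the first. Fix $z \in C' \cap D$. By density, we have to show that $\EE_C f = \EE_{C'} f$ when $f$ is $D_0$-measurable for a finite region $D_0$ with $z \in D_0 \subset D$. Choose finite regions $C'_n \subset C_n$ containing $z$ and increasing to $C'$ and $C$ respectively. Since $\calM(D_0)$ is finite, the hypothesis gives
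\[
\calM(D_0) \setminus \calM(C_n) = \calM(D_0) \setminus \calM(C_n')
\]
for large $n$. Let $\iota$ be an isometry on $C_n$. Its extensions to $\conv(C_n \cup D_0)$ restrict injectively to extensions of $\iota|_{C'_n}$ to $\conv(C_n' \cup D_0)$. By \eqref{eq:walls} and Lemma \ref{lem:count} the two sets of extensions have the same size, so restriction is a bijection. Hence $\EE_{C_n} f = \EE_{C'_n} f$, and we let $n$ tend to infinity.
\end{proof}

\section{Decay along core sequences}
\label{sec:2}
We now prove the factorization described in the introduction. We then estimate its factors, first for general buildings and then for the Bruhat--Tits building of $\SL_3$.

\subsection{Frames and levels}
Let $\Pi$ be a plane such that $\Phi \cap \Pi$ is an irreducible root system of rank two. A \emph{frame} is a system $(\alpha_1, \ldots, \alpha_m)$ of positive roots of $\Phi \cap \Pi$, listed in angular order. Thus $m \in \{3,4,6\}$, the simple roots are $\alpha_1$ and $\alpha_m$, and $\alpha_j$ is a positive combination of $\alpha_i$ and $\alpha_l$ whenever $i<j<l$. The reversed list is again a frame. A point $p \in \Pi$ is \emph{integral} if $\alpha_1(p), \alpha_m(p) \in \ZZ$. Each $\alpha_i$ maps the lattice of integral points onto $\ZZ$. For integral $p$ and $a \leqslant b$ we set
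\[
H_i(p) = [\alpha_i \geqslant \alpha_i(p)], \qquad S_{a,b}(p) = \bigcap_{i=a}^b H_i(p) = H_a(p) \cap H_b(p), \qquad S(p) = S_{1,m}(p).
\]

A region $C$ is \emph{wide} if it contains some $S(p)$. Any two wide regions intersect. The only half-apartments that can contain a wide region are those of the form $[\alpha_i \geqslant k]$. We define the \emph{level} $k_i(C)$ as the largest $k$ with $C \subset [\alpha_i \geqslant k]$, and as $-\infty$ if there is none. The walls which do not cross $C$ are then exactly the walls $\{\alpha_i = k\}$ with $k \leqslant k_i(C)$. So for wide regions $C' \subset C$ and $D$, the hypothesis of Lemma \ref{lem:indep} reads
\begin{equation}
\label{eq:levels}
k_i(C') \leqslant \max\{k_i(C), k_i(D)\} \qquad \text{for all } i.
\end{equation}
The $i$-th level of $S_{a,b}(p)$ is $\alpha_i(p)$ if $a \leqslant i \leqslant b$, and $-\infty$ otherwise.

\subsection{The factorization}
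\label{sec:fact}
Fix a frame and an index $1<j<m$. For integral $p$, let $H_j^+(p) = [\alpha_j \geqslant \alpha_j(p)-1]$ and
\[
A(p) = S_{1,j-1}(p) \cap H_j^+(p), \qquad B(p) = H_j^+(p) \cap S_{j+1,m}(p).
\]
The region $A(p)$ contains $S_{1,j}(p)$, and it is crossed by the wall $\{\alpha_j = \alpha_j(p)\}$ because $\alpha_j$ is not bounded below on $S_{1,j-1}(p)$. Its levels are thus $\alpha_i(p)$ for $i<j$, then $\alpha_j(p)-1$, and $-\infty$ for $i>j$. Those of $B(p)$ are symmetric. By \eqref{eq:levels},
\begin{equation}
\label{eq:AB}
\EE_{A(p)} = \EE_{S_{1,j-1}(p)} \EE_{H_j^+(p)}, \qquad \EE_{B(p)} = \EE_{H_j^+(p)} \EE_{S_{j+1,m}(p)}.
\end{equation}

Write $\alpha_j = a\alpha_1 + b\alpha_m$, and let $v = v_j$ be the integral vector with $\alpha_1(v) = -b$ and $\alpha_m(v) = a$. Then $\alpha_i(v)$ is negative for $i<j$, zero for $i=j$, and positive for $i>j$. Following \cite{RT}, we call $(p+tv : t \geqslant 0)$ a \emph{core sequence}. We set
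\[
A_t = A(p+tv), \qquad B_t = B(p+tv), \qquad H = H_j(p).
\]
The regions $A_t$ increase with $t$, and the regions $B_t$ decrease.

\begin{proposition}
\label{prop:fact}
The operator $\EE_H$ commutes with all $\EE_{A_t}$ and $\EE_{B_t}$, and for every $n \geqslant 0$,
\[
\EE_{A_0} \EE_{B_n} = (\EE_{A_0}\EE_{B_0})(\EE_{A_1}\EE_{B_1}) \cdots (\EE_{A_n}\EE_{B_n}).
\]
\end{proposition}
\begin{proof}
The levels of $A_t \cap H = S_{1,j}(p+tv)$ are the maxima of those of $A_t$ and $H$. So $\EE_{A_t}$ commutes with $\EE_H$ by Lemma \ref{lem:indep}, and likewise $\EE_{B_t}$.

Next, let $C' = A_{t+1} \cap B_t$. It contains $S(p+(t+1)v)$ and $S(p+tv)$. Hence $k_i(C') \leqslant k_i(A_{t+1})$ for $i<j$, and $k_i(C') \leqslant k_i(B_t)$ for $i>j$. The point $p+(t+\frac12)v$ lies on the wall $\{\alpha_j = \alpha_j(p)\}$ and satisfies strictly all the inequalities defining $C'$, so $k_j(C') = \alpha_j(p)-1$. By \eqref{eq:levels}, the operators $\EE_{A_{t+1}}$ and $\EE_{B_t}$ commute. For $t<n$ we have $A_t \subset A_{t+1}$ and $B_n \subset B_t$, whence
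\[
\EE_{A_t}\EE_{B_n} = \EE_{A_t}\EE_{A_{t+1}}\EE_{B_t}\EE_{B_n} = (\EE_{A_t}\EE_{B_t})\, \EE_{A_{t+1}}\EE_{B_n}.
\]
The formula follows by iteration.
\end{proof}

We say that a Banach space $E$ is \emph{tame} for $\scrX$, with constants $(K_0, \varepsilon_0)$, if $\varepsilon_0>0$ and
\begin{equation}
\label{eq:tame}
\big\| \EE_{A_0} (1-\EE_H) \EE_{B_n} \big\| \leqslant K_0 e^{-\varepsilon_0 n}
\end{equation}
for all frames and all $j$, $p$ and $n$. Tameness is preserved by renorming. The adjoint of the operator in \eqref{eq:tame} is an operator of the same form for the reversed frame, and $L^2(\calF;E^*)$ embeds isometrically in the dual of $L^2(\calF;E)$. Therefore the dual of a tame space is tame, with the same constants.

\subsection{Uniformly convex spaces}

\begin{lemma}
\label{lem:gap}
Let $E$ be uniformly convex. There is $\theta \in (0,1)$, depending only on $\scrX$ and on the modulus of convexity of $E$, such that $\|\EE_{A(p)}\EE_{B(p)} f\| \leqslant \theta \|f\|$ for all $f \in L^2(\calF;E)$ with $\EE_{S(p)} f = 0$.
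\end{lemma}
\begin{proof}
We measure levels from $p$, that is we write as if $p=0$, and we drop $p$ from the notation.

\medskip\noindent
{\bf Step 1.} We reduce the problem to a finite set. Choose a simplex of codimension two in $\{\alpha_1 = \alpha_m = 0\}$, and let $R$ be the region formed by the $2m$ alcoves containing it. The walls crossing $R$ are the $m$ walls $\{\alpha_i = 0\}$, and $R \cap S$ is a single alcove $z$. Set
\[
S' = \conv(S \cup R), \qquad A' = \conv\big(S \cup (R \cap A)\big), \qquad B' = \conv\big(S \cup (R \cap B)\big).
\]
By \eqref{eq:walls}, the level $k_i(A')$ is $0$ for $i<j$ and $-1$ for $i \geqslant j$, while $k_i(B')$ is $-1$ for $i \leqslant j$ and $0$ for $i>j$. Two applications of \eqref{eq:levels} give
\[
\EE_A\EE_B = \EE_{A'}\EE_B = \EE_{A'}\EE_{B'}.
\]
Since $S \subset B' \subset S'$, we may replace $f$ by $\EE_{S'} f$. It is then a function of the pair $(\varphi|_S, \varphi|_R)$.

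No wall crosses both $S$ and $R$, so $\EE_S\EE_R = \EE_z$. On $\calF(z,x)$ the variables $\varphi|_S$ and $\varphi|_R$ are thus independent. The second is uniformly distributed on the set $\calA$ of apartments through $x$ of a residue of $\scrX$, which is a finite thick generalized $m$-gon. For fixed $\varphi|_S$, the function $f$ has mean zero on $\calA$. The operators $\EE_{A'}$ and $\EE_{B'}$ act on it as the averaging operators $P$ and $Q$ of two partitions of $\calA$, given by restriction to $R \cap A$ and to $R \cap B$. These two sets are galleries which leave $z$ in opposite directions and contain $m-j+1$ and $j$ further alcoves. By Lemma \ref{lem:polygon}, any two elements of $\calA$ are joined by a chain in which consecutive terms lie in a common class of one of the two partitions.

\medskip\noindent
{\bf Step 2.} Let $N = |\calA|$, and give $\calA$ its uniform probability measure. Let $f \in L^2(\calA;E)$ have mean zero and norm one, and put $g = Qf$. The function $g$ is constant on the classes of $Q$, and it oscillates by at most $2\sqrt{N}\|g-Pg\|$ on each class of $P$. Since it has mean zero, the chains of Step 1 give $\|g\| \leqslant 2N^{3/2}\|g-Pg\|$. So either $\|g\| \leqslant \frac12$, or $\|g - Pg\| \geqslant \frac14 N^{-3/2}$. The space $L^2(\calA;E)$ is uniformly convex, with a modulus controlled by that of $E$ \cite{Day}. In the second case
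\[
\|Pg\| = \big\|P\big(\tfrac12(g+Pg)\big)\big\| \leqslant \big\|\tfrac12(g+Pg)\big\|
\]
is therefore bounded away from $1$. Since $N \leqslant \max_i q_i^6$, we get $\|PQf\| \leqslant \theta$ with a uniform $\theta<1$. It remains to integrate over $\varphi|_S$ and to sum over $x$.
\end{proof}

\begin{theorem}
\label{thm:tame}
Every superreflexive Banach space is tame for $\scrX$.
\end{theorem}
\begin{proof}
We may assume that the space is uniformly convex. By Proposition \ref{prop:fact}, the operator in \eqref{eq:tame} equals $(\EE_{A_0}\EE_{B_0}) \cdots (\EE_{A_n}\EE_{B_n})(1-\EE_H)$, and each factor preserves the kernel of $\EE_H$. Since $S(p+tv) \subset H$, Lemma \ref{lem:gap} applies to each $\EE_{A_t}\EE_{B_t}$ on this kernel. The norm is thus at most $2\theta^{n+1}$.
\end{proof}

\subsection{The Bruhat--Tits building of $\SL_3$}
When root groups are available, we obtain more spaces, and constants which do not depend on the thickness. This will be used only in Section \ref{sec:5}. A theorem of Bourgain \cite{Bou}, in the form used in \cite{Laf09}, states the following. If $E$ has non-trivial type, there are $C, \sigma > 0$ such that
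\begin{equation}
\label{eq:Bourgain}
\frac1q \sum_{b \in \FF_q} \Big\| \frac1q \sum_{a \in \FF_q} e^{2\pi i ab/q} \xi_a \Big\|^2 \leqslant \big(C q^{-\sigma}\big)^2 \, \frac1q \sum_{a \in \FF_q} \|\xi_a\|^2
\end{equation}
for all primes $q$ and all $\xi_a \in E$. The next proof is Lafforgue's argument, with attention paid to the dependence on $q$.

\begin{proposition}
\label{prop:SL3}
Given $C, \sigma>0$, there are $q_0$ and $K_0$ such that, for each prime $q \geqslant q_0$, every space satisfying \eqref{eq:Bourgain} is tame for the building of $\SL_3(\QQ_q)$, with constants $(K_0, \log 2)$.
\end{proposition}
\begin{proof}
The group $G = \SL_3(\QQ_q)$ acts transitively on $\calF$ and preserves $\mu$. The stabilizer of the standard apartment $\varphi_0$ is the compact diagonal group $T_0$. We view functions on $\calF$ as right $T_0$-invariant functions on $G$, and we let $\rho$ be the right regular representation on $L^2(G;E)$. For a region $D$, the operator $\EE_D$ is the average of $\rho$ over the pointwise stabilizer of $\varphi_0(D)$.

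Here $m=3$ and $j=2$. Let $U_i(k)$ be the subgroup of the root group of $\alpha_i$ which fixes $\varphi_0([\alpha_i \geqslant k])$, with $U_i(-\infty) = \{1\}$. The three root groups form a Heisenberg group whose center is the second one. We have $U_i(k)/U_i(k-1) \simeq \FF_q$, and the commutator map $U_1(k) \times U_3(l) \to U_2(k+l)$ induces the multiplication of $\FF_q$, up to sign. The stabilizer of a wide region $D$ is $U_D T_0$, where $U_D = \prod_i U_i(k_i(D))$. We may therefore extend $\EE_D$ to $L^2(G;E)$ as the average of $\rho$ over $U_D$.

Let $k = \alpha_2(p)$. Then $\EE_{H_2^+(p)} - \EE_H = \sum_\chi e_\chi$, where $\chi$ runs over the non-trivial characters of $U_2(k)/U_2(k-1)$ and $e_\chi$ is the contractive projection onto the $\chi$-eigenvectors. Each $e_\chi$ commutes with all $\EE_{A_t}$ and $\EE_{B_t}$.

Suppose that $f = e_\chi f = \EE_{B_t} f$. For $a \in \FF_q$, let $f_a$ be the average of $\rho(x)f$ over the elements $x \in U_1(\alpha_1(p+tv))$ with residue $a$. Then $\|f_a\| \leqslant \|f\|$ and $\EE_{A_t} f = q^{-1}\sum_a f_a$. If $y \in U_3(\alpha_3(p+tv))$ has residue $b$, then $\rho(y)f = f$, and so
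\[
\rho(y) \EE_{A_t} f = \frac1q \sum_{a \in \FF_q} \chi(\pm ab) f_a.
\]
The left-hand side has norm $\|\EE_{A_t}f\|$. By Fubini's theorem $L^2(G;E)$ satisfies \eqref{eq:Bourgain}, hence $\|\EE_{A_t}f\| \leqslant Cq^{-\sigma}\|f\|$.

By Proposition \ref{prop:fact}, the norm in \eqref{eq:tame} is thus at most $q(Cq^{-\sigma})^{n+1}$. If $Cq^{-\sigma/2} \leqslant \frac12$ and $n \geqslant 2/\sigma$, this is at most $2^{-n}$. The norm is always at most $2$, so we may take $K_0 = 2^{1+2/\sigma}$.
\end{proof}

\section{Pairs of half-apartments}
\label{sec:3}
In this section $E$ is tame with constants $(K_0,\varepsilon_0)$. All other constants depend only on $\Phi$, $K_0$ and $\varepsilon_0$. Our aim is to show that, seen from near the origin, a function of a distant alcove can be replaced by a function of a half-apartment pointing in any chosen direction.

\subsection{Staircases}
Fix a frame. A \emph{staircase} is a sequence $(p_1, \ldots, p_m)$ of integral points such that
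\begin{equation}
\label{eq:stair}
\alpha_i(p_{i+1}-p_i) \leqslant 0 \leqslant \alpha_{i+1}(p_{i+1}-p_i) \qquad \text{for } 1 \leqslant i < m.
\end{equation}
Because of the angular order, $\alpha_l(p_{i+1}-p_i)$ is then non-positive for all $l \leqslant i$, and non-negative for all $l>i$.

\begin{lemma}
\label{lem:stair}
For a staircase, put $L_j = \EE_{H_1(p_1)} \cdots \EE_{H_j(p_j)}$ and $R_j = \EE_{H_j(p_j)} \cdots \EE_{H_m(p_m)}$. Then
\[
L_j = L_j \, \EE_{S_{1,j}(p_j)} \qquad\text{and}\qquad R_j = \EE_{S_{j,m}(p_j)} \, R_j.
\]
\end{lemma}
\begin{proof}
The first identity is trivial for $j=1$. For $j>1$ we have $\alpha_l(p_j) \leqslant \alpha_l(p_{j-1})$ for all $l<j$, so \eqref{eq:levels} gives
\[
\EE_{S_{1,j-1}(p_{j-1})} \EE_{H_j(p_j)} = \EE_{S_{1,j-1}(p_{j-1})} \EE_{S_{1,j}(p_j)}.
\]
The first identity follows by induction on $j$. The second one is symmetric.
\end{proof}

\begin{theorem}
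\label{thm:smooth}
There are $K_1, \varepsilon_1>0$ with the following property. For any frame and any integers $a$, $b$ and $l \geqslant 0$, the regions $H = [\alpha_1 \geqslant a]$, $G = [\alpha_m \geqslant b]$ and $S = H \cap [\alpha_m \geqslant b-l]$ satisfy
\[
\big\|(\EE_H - \EE_S)\EE_G\big\| \leqslant K_1 e^{-\varepsilon_1 l}.
\]
\end{theorem}
\begin{proof}
Measuring levels from a suitable integral point, we write as if $a=b=0$. For $k \in \ZZ^m$ put
\[
T(k) = \EE_{[\alpha_1 \geqslant k_1]} \cdots \EE_{[\alpha_m \geqslant k_m]}.
\]

\medskip\noindent
{\bf Step 1.} Let $(p_i)$ be a staircase, and let $k_i = \alpha_i(p_i)$. Let $1<j<m$ and $N \geqslant 0$, and suppose that we still have a staircase after replacing $p_j$ by $p_j' = p_j + Nv_j$. Let $k'$ be obtained from $k$ by subtracting $1$ from $k_j$. We claim that
\begin{equation}
\label{eq:step}
\|T(k') - T(k)\| \leqslant K_0 e^{-\varepsilon_0 N}.
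\end{equation}
Indeed,
\[
T(k') - T(k) = L_{j-1} \, \EE_{H_j^+(p_j)} \big(1-\EE_{H_j(p_j)}\big) \EE_{H_j^+(p_j)} \, R_{j+1}.
\]
The two staircase conditions give $S_{1,j-1}(p_{j-1}) \subset S_{1,j-1}(p_j)$ and $S_{j+1,m}(p_{j+1}) \subset S_{j+1,m}(p_j')$. By Lemma \ref{lem:stair}, we may insert $\EE_{S_{1,j-1}(p_j)}$ after $L_{j-1}$, and $\EE_{S_{j+1,m}(p_j')}$ before $R_{j+1}$. Then \eqref{eq:AB} yields
\[
T(k') - T(k) = L_{j-1} \, \EE_{A(p_j)} \big(1-\EE_{H_j(p_j)}\big) \EE_{B(p_j')} \, R_{j+1},
\]
and \eqref{eq:step} follows from \eqref{eq:tame}.

\medskip\noindent
{\bf Step 2.} Fix a staircase $(b_1, \ldots, b_m)$ for which all the inequalities \eqref{eq:stair} are strict, and translate it so that $\alpha_1(b_1) = \alpha_m(b_m) = 0$. Then $\alpha_1(b_i)<0$ for $i>1$, and $\alpha_m(b_i)<0$ for $i<m$. In particular $\alpha_i(b_i)<0$ for $1<i<m$. Put $k^{(n)} = (n\alpha_i(b_i))_i$.

We pass from $k^{(n)}$ to $k^{(n+1)}$ in a bounded number of steps, each of which lowers one of the middle coordinates by $1$. Every vector $k$ met on the way has the form $(\alpha_i(p_i))_i$, with integral points $p_i$ at bounded distance from $nb_i$. Since the inequalities for $(b_i)$ are strict, there is $\eta>0$ such that Step 1 applies with $N = \lfloor \eta n \rfloor$ for all large $n$. Hence $\|T(k^{(n+1)}) - T(k^{(n)})\| \leqslant K e^{-\varepsilon_0\eta n}$.

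As $n \to \infty$, the middle factors of $T(k^{(n)})$ tend strongly to the identity. Therefore
\[
\|\EE_H\EE_G - T(k^{(n)})\| \leqslant K e^{-\varepsilon_0 \eta n}.
\]
Take $n = \lfloor l/|\alpha_m(b_1)| \rfloor$, so that $S(nb_1) \subset S$. By Lemma \ref{lem:stair} we have $(1-\EE_S)T(k^{(n)}) = 0$. Since $(\EE_H - \EE_S)\EE_G = (1-\EE_S)\EE_H\EE_G$, the theorem follows.
\end{proof}

\subsection{Turning a half-apartment}
The region $S$ of Theorem \ref{thm:smooth} lies in a half-apartment with root $\alpha_{m-1}$. We can therefore iterate the theorem while turning from one root to the next.

\begin{proposition}
\label{prop:turn}
There are $n_0, K_2, \varepsilon_2>0$ with the following property. Let $w \in W^a$ have length $n \geqslant n_0$, let $i \in I$, and put $c' = r_i c$ and $R = \{c,c'\}$. Then there are an integer $J \leqslant |\Phi|$, half-apartments $G_0, \ldots, G_J$, and for $0 \leqslant t<J$ a half-apartment $H_t$, a region $S_t$ and an alcove $z_t$, such that:
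\begin{enumerate}
\item $wc \in G_0$, and $G_J$ is the half-apartment containing $c$ but not $c'$;
\item $R \subset H_t$, $\; z_t \in H_t \cap G_t \subset S_t \subset H_t \cap G_{t+1}$, and $d(c,z_t) \leqslant K_2 n$;
\item the operator $D_t = (\EE_{H_t} - \EE_{S_t})\EE_{G_t}$ has norm at most $K_2 e^{-\varepsilon_2 n}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\beta \to \beta'$ if some frame has $\alpha_m = \beta$ and $\alpha_{m-1} = \beta'$. This holds for any two neighboring roots of an irreducible system $\Phi \cap \Pi$, so any two roots of such a system are joined by a chain of arrows. Two roots which are neither orthogonal nor proportional lie in such a system. Since $\Phi$ is irreducible of rank at least two, any two of its roots are joined by a chain of at most $|\Phi|$ arrows.

There are $n$ walls between $c$ and $wc$, and they fall into $|\Phi|/2$ parallelism classes. For large $n$ there is thus a root $\beta_0$ with $wc \in [\beta_0 \geqslant b_0]$, where $b_0 = \lfloor n/|\Phi| \rfloor$. The half-apartment containing $c$ but not $c'$ is $[\gamma \geqslant k]$ for some root $\gamma$ and some $k \in \{0,-1\}$. Choose a chain $\beta_0 \to \cdots \to \beta_J = \gamma$, and let $\gamma_t$ be the first root of a frame which realizes $\beta_t \to \beta_{t+1}$. For $t<J$, define
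\[
l_t = \lfloor b_t/2 \rfloor, \qquad b_{t+1} = b_t - l_t - 6,
\]
and
\[
H_t = [\gamma_t \geqslant -2], \qquad G_t = [\beta_t \geqslant b_t], \qquad S_t = H_t \cap [\beta_t \geqslant b_t - l_t].
\]
For large $n$, all the numbers $b_t$ and $l_t$ lie between a fixed positive multiple of $n$ and $n$.

Every root is at least $-2$ on $c$ and $c'$, so $R \subset H_t$. We have $\beta_{t+1} = x\gamma_t + y\beta_t$ with $1 \leqslant x,y \leqslant 3$. Hence $S_t \subset [\beta_{t+1} \geqslant b_{t+1}] \subset G_{t+1}$, and this includes the case $t+1=J$. The region $H_t \cap G_t$ contains an alcove $z_t$ at distance $O(n)$ from $c$. Finally, (3) is Theorem \ref{thm:smooth}.
\end{proof}

We will use Proposition \ref{prop:turn} together with the following remark. Only one wall crosses $R$, and it crosses neither $G_J$ nor $\Sigma \setminus G_J$. By Lemma \ref{lem:indep},
\begin{equation}
\label{eq:ends}
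\EE_R \EE_{G_J} = \EE_c \qquad\text{and}\qquad \EE_R \EE_{\Sigma \setminus G_J} = \EE_{c'}.
\end{equation}
If $\ell(r_i w) < \ell(w)$, then both $c'$ and $wc$ belong to $\Sigma \setminus G_J$.

\section{Strong property (T)}
\label{sec:4}
We now bring in a lattice $\Gamma$ and prove Theorems \ref{thm:A} and \ref{thm:B}. Both follow from one convergence statement for averages over spheres. The space $E$ is tame, and constants depend on it only through $(K_0,\varepsilon_0)$.

\subsection{Averaging operators}
In this subsection $\Gamma$ preserves types. Let $Z \subset C(\scrX)$ be a set of representatives of the orbits, each chosen as close as possible to $o$, and put
\[
V(s) = \sum_{y \in Z} |\Gamma_y|^{-1} e^{2s\, d(o,y)}.
\]
Thus $V(0)<\infty$. For $w \in W^a$ and $u : C(\scrX) \to \CC$, let $T_w u(x)$ be the average of $u$ over the chambers $y$ with $\delta(x,y) = w$. We say that $u$ is an \emph{$s$-coefficient} if there are maps $\xi : \Gamma \to E^*$ and $\eta : C(\scrX) \to E$ such that
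\[
u(g^{-1}y) = \langle \xi(g), \eta(y) \rangle, \qquad \|\xi(g)\| \leqslant e^{s|g|}, \qquad \|\eta(y)\| \leqslant e^{s\,d(o,y)}.
\]

\begin{proposition}
\label{prop:coef}
There are $s_0, \varepsilon_3>0$, and constants $K_x$ for $x \in C(\scrX)$, with the following property. If $0 \leqslant s \leqslant s_0$, if $u$ is an $s$-coefficient, and if $\delta(x,x') = r_i$, then for all $w \in W^a$,
\[
|T_w u(x) - T_{r_i w} u(x')| \leqslant K_x V(s) e^{-\varepsilon_3 \ell(w)}.
\]
\end{proposition}
\begin{proof}
Exchanging $(w,x)$ and $(r_iw,x')$ if necessary, we assume that $\ell(r_iw) < \ell(w) = n$. Since $|u(y)| \leqslant e^{s\,d(o,y)}$, we may also assume that $n \geqslant n_0$. We use the notation of Proposition \ref{prop:turn}.

Put $f_0(\varphi) = u(\varphi(wc))$ and $f_{t+1} = \EE_{S_t} f_t$. Then $f_t$ is $G_t$-measurable, and $\EE_R(f_t - f_{t+1}) = \EE_R D_t f_t$ because $R \subset H_t$. By \eqref{eq:ends}, we have $\EE_R f_0 = \EE_{c'} f_0$ and $\EE_R f_J = \EE_c f_J$. Therefore
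\[
\EE_{c'} f_0 - \EE_c f_0 = (1-\EE_c)\EE_R (f_0 - f_J) = \sum_{t<J} (1-\EE_c)\EE_R D_t f_t.
\]
When $\varphi(c) = x$ and $\varphi(c') = x'$, the left-hand side equals $T_{r_iw}u(x') - T_wu(x)$. So it suffices to bound
\[
\mathcal{I} = \int_{\{\varphi|_R = \iota\}} D_t f_t \, {\rm d}\mu
\]
for each $t<J$ and each isometry $\iota$ on $R$ with $\iota(c) = x$.

Put $\eta_0(\varphi) = \eta(\varphi(wc))$ and $\eta_{t+1} = \EE_{S_t}\eta_t$. The conditional expectations commute with $\Gamma$, so $D_tf_t(g^{-1}\varphi) = \langle \xi(g), D_t\eta_t(\varphi) \rangle$. Let $\Delta \leqslant 2(K_2+1)n$ be the diameter of the set formed by $c$, $wc$ and the alcoves $z_t$. Since $z_t \in S_t$, induction on $t$ gives
\begin{equation}
\label{eq:growth}
\|\eta_t(\varphi)\| \leqslant e^{s(t+1)\Delta} \, e^{s\,d(o,\varphi(z_t))}.
\end{equation}

For every $\varphi$ we have $\sum_{y \in Z} |\Gamma_y|^{-1} \#\{g : g\varphi(z_t) = y\} = 1$. We insert this in $\mathcal{I}$ and replace $\varphi$ by $g^{-1}\varphi$, which gives
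\[
\mathcal{I} = \sum_{y \in Z} \frac{1}{|\Gamma_y|} \int_{\calF(z_t,y)} \Big\langle \sum_{g \,:\, g\iota = \varphi|_R} \xi(g), \; D_t\eta_t(\varphi) \Big\rangle \, {\rm d}\mu(\varphi).
\]
The inner sum has at most $|\Gamma_x|$ terms, and each of them has $|g| \leqslant d(o,y) + \Delta + d(o,x)$. The three regions in the definition of $D_t$ contain $z_t$. By \eqref{eq:blocks}, the operator $D_t$ therefore acts on $L^2(\calF(z_t,y);E)$ with norm at most $K_2e^{-\varepsilon_2 n}$. With \eqref{eq:growth} we obtain
\[
|\mathcal{I}| \leqslant |\Gamma_x| \, e^{s\,d(o,x)} \, V(s) \, e^{s(|\Phi|+1)\Delta} \, K_2 e^{-\varepsilon_2 n}.
\]
For small $s_0$, this proves the proposition with $\varepsilon_3 = \varepsilon_2/2$.
\end{proof}

Since $W^a$ is infinite, we can fix a sequence $(w_n)$ with $\ell(w_n) = n$ and $w_{n+1} = r_{i_n} w_n$.

\begin{corollary}
\label{cor:limit}
Let $s \leqslant s_0$ be such that $V(s)<\infty$, and let $u$ be an $s$-coefficient. Then $T_{w_n}u$ converges pointwise to a constant $u_\infty$, and $|T_{w_n}u(o) - u_\infty| \leqslant K V(s) e^{-\varepsilon_3 n}$.
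\end{corollary}
\begin{proof}
Let $\delta(x,x'') = r_i$. By thickness there is a third chamber $x'$ on the common panel. Proposition \ref{prop:coef} compares any two consecutive terms of the list
\[
T_wu(x), \quad T_{r_iw}u(x'), \quad T_wu(x''), \quad T_{r_iw}u(x).
\]
Comparing the first and the last term, we see that $T_{w_n}u(x)$ converges at the stated rate. Comparing the first and the third, we see that the limits at adjacent chambers agree.
\end{proof}

\begin{lemma}
\label{lem:cusp}
We have $V(s)<\infty$ for some $s>0$.
\end{lemma}
\begin{proof}
Let $u$ be $\Gamma$-invariant with $|u| \leqslant 1$. It is a $0$-coefficient for the tame space $\CC$. Sum $u(y')/|\Gamma_y \cap \Gamma_{y'}|$ over the orbits of pairs with $\delta(y,y') = w$, grouping the pairs first by $y$ and then by $y'$. Since spheres of radii $w$ and $w^{-1}$ have the same size, we get
\[
\sum_{y \in Z} |\Gamma_y|^{-1} T_wu(y) = \sum_{y \in Z} |\Gamma_y|^{-1} u(y).
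\]
By dominated convergence, the right-hand side equals $V(0)u_\infty$. Now let $u$ be the indicator function of $\{y : d(y,\Gamma o)>n\}$. Then $T_{w_n}u(o) = 0$. By Corollary \ref{cor:limit}, the sum of $|\Gamma_y|^{-1}$ over the chambers $y \in Z$ with $d(o,y)>n$ decays exponentially in $n$.
\end{proof}

\subsection{An invariant mean on coefficients}
We no longer assume that $\Gamma$ preserves types.

\begin{theorem}
\label{thm:mean}
There are finitely supported probability measures $\nu_n$ on $\Gamma$ with the following property. For every tame space $E$ there are $s, \varepsilon, K>0$ such that, whenever $\psi : \Gamma \to \CC$ has the form
\begin{equation}
\label{eq:psi}
\psi(g^{-1}h) = \langle \xi(g), \eta(h) \rangle, \qquad \|\xi(g)\|_{E^*} \leqslant e^{s|g|}, \quad \|\eta(h)\|_E \leqslant e^{s|h|},
\end{equation}
there is a number $\psi_\infty$ satisfying
\[
|\nu_n(\psi) - \psi_\infty| \leqslant Ke^{-\varepsilon n} \qquad\text{and}\qquad \lim_{n \to \infty} \nu_n\big(\psi(g\,\cdot\,)\big) = \psi_\infty \quad \text{for all } g \in \Gamma.
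\]
\end{theorem}
\begin{proof}
Suppose first that $\Gamma$ preserves types. For a chamber $y$, the set $\Gamma(y) = \{h : h^{-1}y \in Z\}$ is finite and non-empty, and $\Gamma(gy) = g\Gamma(y)$. By the choice of $Z$, its elements satisfy $|h| \leqslant d(o,y) + d(h^{-1}y,o) \leqslant 2d(o,y)$. Let $u_\psi(y)$ be the average of $\psi$ over $\Gamma(y)$, and define
\[
\nu_n(\psi) = T_{w_n}u_\psi(o).
\]
Then $\nu_n(\psi(g\,\cdot\,)) = T_{w_n}u_\psi(go)$. Averaging $\eta$ over $\Gamma(y)$ shows that $u_\psi$ is a $2s$-coefficient. The conclusion follows from Corollary \ref{cor:limit} and Lemma \ref{lem:cusp}.

In general, the type-preserving subgroup $\Gamma_0$ has finite index. Let $\nu_n^0$ be its measures, and let $\nu_n$ be the average of the left translates $t\nu_n^0$ over a set of representatives $t$ of $\Gamma/\Gamma_0$. Since $\psi(tg^{-1}h) = \langle \xi(gt^{-1}), \eta(h) \rangle$, the function $e^{-s|t|}\psi(t\,\cdot\,)$ satisfies \eqref{eq:psi} on $\Gamma_0$. This gives the first assertion. For the second, write $gt = t'h$ with $h \in \Gamma_0$, and note that $t \mapsto t'$ permutes the representatives.
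\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The space $E$ is tame by Theorem \ref{thm:tame}. For unit vectors $a \in E^*$ and $b \in E$, the function $\psi(g) = L^{-2}\langle a, \pi(g)b \rangle$ satisfies \eqref{eq:psi}, with $\xi(g) = L^{-1}\pi(g^{-1})^*a$ and $\eta(h) = L^{-1}\pi(h)b$. By Theorem \ref{thm:mean}, the operators $\pi(\nu_n)$ converge in norm, at the stated rate, to an operator $P$ with $\pi(g)P = P$. Since $P$ fixes every invariant vector, it is a projection onto the invariant vectors.

The dual $E^*$ is tame with the same constants. Let $\check\nu_n$ be the image of $\nu_n$ under inversion. The same argument, applied to the contragredient representation, shows that $\pi(\check\nu_n)$ converges to an operator $Q$ with $Q\pi(g) = Q$. Then $QP = Q$ and $QP = P$, so $P\pi(g) = P$.

If $\Gamma$ is undistorted, then strong property (T) follows at once. Let $g\cdot a = \pi(g)a + b(g)$ be an affine isometric action on $E$. The representation $(a,\lambda) \mapsto (\pi(g)a + \lambda b(g), \lambda)$ on the superreflexive space $E \oplus \CC$ has norm $O(1+|g|)$. Its projection $P$ preserves the last coordinate, so $P(0,1) = (a,1)$ where $a$ is a fixed point.
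\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The unit ball of the space $M_0A(\Gamma)$ of completely bounded Fourier multipliers consists of the functions \eqref{eq:psi} with $E$ a Hilbert space and $s=0$ \cite{Jol}. This space is the dual of the completion $Q(\Gamma)$ of $\ell^1(\Gamma)$ for the dual norm. The approximation property says that the constant function $1$ lies in the weak-$*$ closure of the finitely supported functions \cite{HK}.

By Theorem \ref{thm:mean}, the sequence $(\nu_n)$ converges in $Q(\Gamma)$. Its limit $\nu$ is a weak-$*$ continuous, positive, left-invariant functional with $\nu(1) = 1$. The group $\Gamma$ is infinite, so $\nu$ vanishes on finitely supported functions. Hence the approximation property fails. It is implied by weak amenability, and it is equivalent to the operator space approximation property of $C_r^*(\Gamma)$ \cite{HK}.
\end{proof}

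\section{Hyperbolic groups}
\label{sec:5}
In this section $\scrX$ is the building of $\SL_3(\QQ_q)$ for a large prime $q$, and its chambers are equilateral triangles of side one. We remove enough chambers to destroy all apartments, but so few that Proposition \ref{prop:turn} can still be used at one large scale.

\subsection{Removing chambers}
Take a non-backtracking path of length three in the link of a vertex. There are $q$ other such paths with the same ends. Their first edges are $q$ distinct chambers of $\scrX$, and so are their second edges and their third edges. We call each of these three sets a \emph{pencil}. In particular, the chambers through an edge of $\scrX$, with any one of them omitted, form a pencil.

\begin{lemma}
\label{lem:LLL}
Let $0<\kappa<\frac14$. For every large prime $q$ there are a cocompact lattice $\Gamma < \SL_3(\QQ_q)$, acting freely with simplicial quotient, and a $\Gamma$-invariant set $\calB$ of chambers, such that each pencil contains at most $\kappa q$ elements of $\calB$ and each apartment contains at least one.
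\end{lemma}
\begin{proof}
Let $\rho = \lceil \sqrt{q}\, \rceil$. A \emph{flat triangle} is the image under some $\varphi \in \calF$ of a triangle of side $\rho$ bounded by walls. It consists of $\rho^2$ chambers. Fewer than $3\rho$ walls cross such a triangle, so by Lemma \ref{lem:count} a given chamber lies in at most $2\rho^2q^{3\rho}$ flat triangles. It lies in $O(q^5)$ pencils.

Cocompact lattices in $\SL_3(\QQ_q)$ exist \cite{BH78} and are residually finite. We can thus choose $\Gamma$ so that its non-trivial elements move every vertex by more than $10\rho$. The chambers of a pencil or of a flat triangle then lie in distinct orbits. Put each orbit in $\calB$ with probability $\kappa/2$, independently. By Chernoff's bound, a given pencil has more than $\kappa q$ elements in $\calB$ with probability at most $e^{-\kappa q/6}$. A given flat triangle misses $\calB$ with probability at most $e^{-\kappa q/2}$.

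There are finitely many such events, and each shares a variable with at most $N = q^{O(\sqrt{q})}$ others. For large $q$ we have $e(N+1)e^{-\kappa q/6} \leqslant 1$. By the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}, with positive probability none of the events occurs.
\end{proof}

We call the chambers in $\calB$ \emph{bad} and the others \emph{good}. For an alcove $z$, let $\chi_z$ be the indicator function of $\{\varphi : \varphi(z) \in \calB\}$. Then
\begin{equation}
\label{eq:sparse}
\EE_D \chi_z \leqslant \kappa \qquad \text{for every region } D \text{ with } z \notin D.
\end{equation}
Indeed, there is a half-apartment $H \supset D$ which does not contain $z$ and whose wall contains a vertex of $z$. Let $R$ be the set of the six alcoves at this vertex. Lemma \ref{lem:indep} gives $\EE_H\chi_z = \EE_{H \cap R}\chi_z$. Given $\varphi|_{H \cap R}$, the chamber $\varphi(z)$ is uniformly distributed in a pencil. Hence $\EE_H \chi_z \leqslant \kappa$, which implies \eqref{eq:sparse}.

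Let $\scrX^\circ$ be obtained from $\scrX$ by removing the interiors of the bad chambers. Let $\scrY$ be its universal cover, and put $\Lambda = \pi_1(\Gamma \backslash \scrX^\circ)$. This group acts freely and cocompactly on $\scrY$.

\begin{lemma}
\label{lem:hyp}
The complex $\scrY$ is ${\rm CAT}(0)$, and $\Lambda$ is a non-elementary hyperbolic group. For large $q$, every edge of $\scrY$ lies in at least three triangles, and any two triangles are joined by a gallery.
\end{lemma}
\begin{proof}
The links of $\scrY$ are subgraphs of the links of $\scrX$. They have girth at least six, so $\scrY$ is ${\rm CAT}(0)$. Suppose that $\scrY$ contains a flat plane. Since $\scrY$ has dimension two, this plane is a union of triangles, with six of them around each vertex. A hexagon in a link of $\scrX$ is an apartment of that link. So the plane maps to $\scrX$ by a local isometry, hence by an isometric embedding. Its image is an apartment \cite[Theorem 11.53]{AB} without bad chambers, which is impossible. By the flat plane theorem \cite[Theorem III.H.1.5]{BH}, the group $\Lambda$ is hyperbolic. It surjects onto $\Gamma$, so it is non-elementary.

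A link of $\scrX$ is a $(q+1)$-regular graph with second eigenvalue $\sqrt{q}$. Thus a set $U$ containing at most half of its vertices has at least $\frac12(q+1-\sqrt{q})|U|$ outgoing edges. We have removed at most $\kappa q+1$ edges at each vertex. For large $q$, the links of $\scrY$ are therefore connected and have all degrees at least three. This gives the last assertions.
\end{proof}

\subsection{Fixed points}

\begin{theorem}
\label{thm:fixed}
Let $C, \sigma>0$. If $\kappa$ is small enough, and $q$ is large enough in terms of $\kappa$, $C$ and $\sigma$, then $\Lambda$ has property $({\rm F}_E)$ for every Banach space $E$ satisfying \eqref{eq:Bourgain}.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:SL3}, for large $q$ Proposition \ref{prop:turn} holds with $n_0$, $K_2$ and $\varepsilon_2$ depending only on $C$ and $\sigma$. The same will be true of all constants $K$ below. Let $\Lambda$ act on $E$ by affine isometries, and let $u$ be an equivariant map from the triangles of $\scrY$ to $E$. We are going to halve its energy.

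\medskip\noindent
{\bf Step 1.} We first define parallel transport. For each good chamber $x$, choose a triangle $\hat{x}$ of $\scrY$ lying over the image of $x$ in $\Gamma \backslash \scrX^\circ$, and depending only on that image. For adjacent good chambers $x$ and $x'$, let $\lambda \in \Lambda$ be the element such that $\lambda\hat{x}'$ is adjacent to $\hat{x}$, and put
\[
\tau_{x,x'}(\xi) = \lambda \cdot \big(u(\hat{x}') + \xi\big) - u(\hat{x}), \qquad \xi \in E.
\]
If $x$ or $x'$ is bad, put $\tau_{x,x'} = 0$. These maps are affine and $1$-Lipschitz. Let $N$ be the number of $\Gamma$-orbits of ordered pairs of distinct adjacent chambers of $\scrX$. The energy $\calE(u)$ is defined by
\[
N\calE(u)^2 = \sum_{(x,x')} \|\tau_{x,x'}0\|^2 = \sum_{(y,y')} \|u(y) - u(y')\|^2.
\]
The first sum runs over these orbits, and the second over the $\Lambda$-orbits of ordered pairs of adjacent triangles of $\scrY$.

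Fix a reduced word for each element of $W^a$. This selects a minimal gallery between any two chambers $x$ and $y$, and we let $\tau_{x,y}$ be the composition of the maps $\tau$ along it. Let $U_w(x)$ be the average of $\tau_{x,y}0$ over the chambers $y$ with $\delta(x,y) = w$. We define a new equivariant map $u_w$ by
\[
u_w(\hat{x}) = u(\hat{x}) + U_w(x).
\]
Then $\sup \|u_w - u\| \leqslant \ell(w)\sqrt{N}\,\calE(u)$.

For alcoves $a$ and $b$, we write $\tau_{a,b}$ for the function $\varphi \mapsto \tau_{\varphi(a),\varphi(b)}$. It is $\Gamma$-invariant and $\conv\{a,b\}$-measurable. We denote by $\|\cdot\|_2$ the $L^2$-norm on $\Gamma\backslash\calF$, for the measure normalized to have mass one. On this space the operators $\EE_D$ are still conditional expectations. For any alcove $z$, a fundamental domain is given by finitely many sets $\calF(z,x)$. By \eqref{eq:blocks}, the bound for $D_t$ in Proposition \ref{prop:turn} therefore holds for $\|\cdot\|_2$.

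\medskip\noindent
{\bf Step 2.} We estimate the effect of the bad chambers. Let $\ell(r_iw)<\ell(w) = n$ with $n \geqslant n_0$, and take the notation of Proposition \ref{prop:turn}. Put $z_J = c$. Choose a region $\Theta$ with at most $Kn^2$ alcoves which contains $R$, $wc$ and all the $z_t$. For adjacent alcoves let $e_{ab} = \|\tau_{a,b}0\|$, and let $e$ be the sum of the functions $e_{ab}$ over the ordered adjacent pairs in $\Theta$. Then $\|e_{ab}\|_2 \leqslant \sqrt{3}\,\calE(u)$, and
\begin{equation}
\label{eq:dom}
\|\tau_{a,b}\,\xi\| \leqslant \|\xi\| + e \qquad \text{for all } a,b \in \Theta.
\end{equation}
Let $\chi$ be the indicator function of the event that $\varphi(\Theta)$ meets $\calB$. Where $\chi = 0$, the convex polygon $\varphi(\Theta)$ lifts to $\scrY$. Consequently
\begin{equation}
\label{eq:flat}
\tau_{a,b}\,\tau_{b,b'} = \tau_{a,b'} \qquad \text{on } \{\chi = 0\}, \text{ for all } a,b,b' \in \Theta.
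\end{equation}

We claim that every product $P$ of operators $\EE_D$, the empty product included, satisfies
\begin{equation}
\label{eq:error}
\|Pe\|_2 \leqslant Kn^2\calE(u) \qquad\text{and}\qquad \|\chi\, Pe\|_2 \leqslant Kn^3\sqrt{\kappa}\,\calE(u).
\end{equation}
The first bound is clear. For the second, Jensen's inequality gives
\[
\|\chi\, Pe_{ab}\|_2^2 \leqslant \sum_{z \in \Theta} \int \chi_z \, P(e_{ab}^2) = \sum_{z \in \Theta} \int e_{ab}^2 \, P^*\chi_z.
\]
By \eqref{eq:sparse}, either $P^*\chi_z \leqslant \kappa$ or $P^*\chi_z = \chi_z$. If $z \in \{a,b\}$, then $e_{ab}\chi_z = 0$. Otherwise $\EE_{\{a,b\}}\chi_z \leqslant \kappa$, and $e_{ab}$ is $\{a,b\}$-measurable. In all cases the integral is at most $\kappa\|e_{ab}\|_2^2$. Summing over $z$, taking square roots and summing over $(a,b)$, we obtain \eqref{eq:error}.

\medskip\noindent
{\bf Step 3.} We now turn the half-apartment. Write $f \approx g$ to mean that
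\[
\|f-g\|_2 \leqslant K\omega\,\calE(u), \qquad\text{where } \omega = n^2e^{-\varepsilon_2 n} + n^3\sqrt{\kappa}.
\]
Define
\[
f_0 = \tau_{z_0,wc}0, \qquad f_{t+1} = \tau_{z_{t+1},z_t}\big(\EE_{S_t}f_t\big), \qquad g_t = \EE_R\big(\tau_{c,z_t}f_t\big).
\]
Since $z_0, wc \in G_0$ and $S_t \cup \{z_{t+1}\} \subset G_{t+1}$, each $f_t$ is $G_t$-measurable. By \eqref{eq:dom}, the norms of $f_t$ and $\EE_{S_t}f_t$ are bounded pointwise by sums of $t+1$ functions of the form $Pe$. The map $\tau_{c,z_t}$ is affine and $H_t$-measurable, and $R \subset H_t$. Hence
\[
g_t = \EE_R\big(\tau_{c,z_t}\EE_{H_t}f_t\big) \approx \EE_R\big(\tau_{c,z_t}\EE_{S_t}f_t\big) \approx \EE_R\big(\tau_{c,z_{t+1}}\tau_{z_{t+1},z_t}\EE_{S_t}f_t\big) = g_{t+1}.
\]
Here the first error is at most $\|D_tf_t\|_2$, and the second is controlled by \eqref{eq:dom}, \eqref{eq:flat} and \eqref{eq:error}. Thus $g_0 \approx g_J$. By \eqref{eq:ends}, the function $g_J = \EE_Rf_J$ is $c$-measurable, so $g_0 \approx \EE_cg_0$. Using \eqref{eq:flat}, \eqref{eq:error} and \eqref{eq:ends} once more, we get
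\begin{align*}
\EE_cg_0 &\approx \EE_c(\tau_{c,wc}0) = U_w(\varphi(c)), \\
g_0 &\approx \EE_R(\tau_{c,c'}\tau_{c',wc}0) = \tau_{c,c'}\,\EE_{c'}(\tau_{c',wc}0) = \tau_{c,c'}\,U_{r_iw}(\varphi(c')).
\end{align*}
For adjacent good chambers, $\tau_{x,x'}U_{r_iw}(x') - U_w(x) = u_{r_iw}(\lambda\hat{x}') - u_w(\hat{x})$. We conclude that
\begin{equation}
\label{eq:pair}
\sum_{(y,y')} \|u_w(y) - u_{r_iw}(y')\|^2 \leqslant N\big(K\omega\,\calE(u)\big)^2,
\end{equation}
where the sum runs over the $\Lambda$-orbits of ordered pairs of distinct $i$-adjacent triangles of $\scrY$.

\medskip\noindent
{\bf Step 4.} The left-hand side of \eqref{eq:pair} is symmetric in $w$ and $r_iw$. After enlarging $K$, the inequality therefore holds for a fixed $w$ of length $n$ and all three $i \in I$. Given two triangles $y$ and $y''$ on a common edge, compare $u_w(y)$ and $u_w(y'')$ with $u_{r_iw}(y')$, and average over the other triangles $y'$ on this edge. Such triangles exist by Lemma \ref{lem:hyp}. This shows that the sum of $\|u_w(y) - u_w(y'')\|^2$ over the $i$-adjacent pairs is at most four times the sum in \eqref{eq:pair}. Hence $\calE(u_w) \leqslant K\omega\,\calE(u)$.

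Choose first $n$, and then $\kappa$, so that $K\omega \leqslant \frac12$. Then choose $q$ large. Each application of $u \mapsto u_w$ halves the energy, and by Step 1 the iterates converge to an equivariant map of energy zero. By Lemma \ref{lem:hyp} this map is constant, and its value is a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $E$ has non-trivial type, then it satisfies \eqref{eq:Bourgain} for some $C$ and $\sigma$. So does every space finitely representable in $E$, with the same constants. Theorem \ref{thm:fixed} and Lemma \ref{lem:hyp} provide the group.

If $E$ has trivial type, then $\ell^1$ is finitely representable in $E$ \cite{Pis}, and so are its subspaces. Any infinite countable group $\Lambda$ acts isometrically, with no fixed point, on the affine hyperplane $\{f \in \ell^1(\Lambda) : \sum f = 1\}$.
\end{proof}

\begin{corollary}
There is a finitely generated acylindrically hyperbolic group which has property $({\rm F}_E)$ for every Banach space $E$ of non-trivial type.
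\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:fixed} with $(C,\sigma) = (k,1/k)$ for each integer $k \geqslant 1$. Every space of non-trivial type satisfies \eqref{eq:Bourgain} for one of these pairs. By \cite[Theorem 1.1]{MO}, a countable family of countable acylindrically hyperbolic groups has a common quotient which is finitely generated and acylindrically hyperbolic. Property $({\rm F}_E)$ passes to quotients.
\end{proof}

\appendix
\section{Apartments in finite generalized polygons}
\label{ap:1}
We prove here the connectedness statement used in Lemma \ref{lem:gap}. The eigenvalue method is the one used by Brouwer \cite{Bro} for the geometry far from a chamber. That geometry is disconnected for a few small polygons, but the weaker statement we need has no exceptions.

A finite thick generalized $m$-gon, with $m \in \{3,4,6\}$, is a bipartite graph of diameter $m$ and girth $2m$. Its two classes of vertices have degrees $s+1$ and $t+1$, where $s,t \geqslant 2$, and $s=t$ if $m=3$. On functions with sum zero on each of the two classes, the adjacency operator $T$ has norm $\lambda$, where
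\begin{equation}
\label{eq:FH}
\lambda^2 = s, \qquad \lambda^2 = s+t, \qquad \lambda^2 = s+t+\sqrt{st}
\end{equation}
for $m=3$, $4$ and $6$ respectively \cite{FH}. Fix an edge $v_0v_1$. Let $\calA$ be the set of apartments through it, written as cycles $(v_i : i \in \ZZ/2m\ZZ)$.

\begin{lemma}
\label{lem:polygon}
Let $a,b \geqslant 2$ with $a+b = m+1$. If a function on $\calA$ depends only on $(v_{-a}, \ldots, v_1)$, and also depends only on $(v_0, \ldots, v_{b+1})$, then it is constant.
\end{lemma}
\begin{proof}
Suppose that $F$ is such a function which is real, non-zero and of mean zero. Let $V_i$ be the set of vertices occurring in position $i$. These $2m$ sets are distinguished by the distances to $v_0$ and $v_1$, so they partition the vertices. Every edge joins two consecutive sets. For a uniformly chosen apartment, the vertex $v_i$ is uniform in $V_i$, and the edge $v_iv_{i+1}$ is uniform among the edges between $V_i$ and $V_{i+1}$.

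Geodesics of length less than $m$ are unique. Hence $v_i$ determines $(v_0, \ldots, v_{b+1})$ if $b+1 \leqslant i \leqslant m$, and it determines $(v_{-a}, \ldots, v_1)$ if $m+1 \leqslant i \leqslant 2m-a$. So $F = F_i(v_i)$ for $m-1$ consecutive indices $i$, which include $m$ and $m+1$. Each $F_i$ has sum zero on $V_i$. Extend it by zero, and let $e_i$ be its normalization in $\ell^2$. The vectors $e_i$ are orthonormal, and the compression of $T$ to their span has norm at most $\lambda$.

This compression is tridiagonal with zero diagonal. Since $F_i$ and $F_{i+1}$ agree across every edge,
\[
\langle Te_i, e_{i+1} \rangle = \frac{\#\{\text{edges between } V_i \text{ and } V_{i+1}\}}{\sqrt{|V_i|\,|V_{i+1}|}}.
\]
The graph between $V_m$ and $V_{m+1}$ is biregular with degrees $s$ and $t$, so the corresponding entry is $\sqrt{st}$. For the other indices the degrees are $1$ and $s$, or $1$ and $t$, so the entry is $\sqrt{s}$ or $\sqrt{t}$.

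For $m=3$ we get $\lambda^2 \geqslant s^2$. For $m \geqslant 4$, three consecutive indices including $m$ and $m+1$ give $\lambda^2 \geqslant st + \min\{s,t\}$. For $m=6$ there are five indices, so this inequality is strict by the Perron--Frobenius theorem. Since $st \geqslant 2\max\{s,t\} \geqslant \max\{s,t\} + \sqrt{st}$, each case contradicts \eqref{eq:FH}.
\end{proof}

\end{document}
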